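\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\begin{document}

\title{\textbf{Localization among Poissonian hard spheres.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Anderson localization at low energies, in every dimension, for the
Dirichlet Laplacian outside a Poisson cloud of hard spheres. It follows from a
Wegner estimate, valid at all positive energies for every compactly supported
repulsive scatterer, hard or soft. The estimate also shows that the integrated
density of states is absolutely continuous, and H\"{o}lder continuous of every
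order less than one at positive energies.
\end{abstract}

\section{Introduction}

The Poisson Hamiltonian describes a quantum particle in an amorphous medium.
It is the operator
\begin{equation}
H=-\Delta+\sum_{z\in X}u(\cdot-z),\label{H}
\end{equation}
where $X$ is a homogeneous Poisson process in $\R^d$ and $u\geq0$ is the
potential of one scatterer. If $u=+\infty$ on a ball and $u=0$ elsewhere, then
$H$ is the Dirichlet Laplacian outside a union of randomly placed balls. This
is the hard sphere model of Kac and Luttinger \cite{KL}. Its low energy states
come from rare large holes in the cloud, see \cite{DV,Sz1}, and so one expects
the spectrum near zero to be pure point.

The usual road to such a statement goes through a Wegner estimate \cite{W},
which says that a large box is unlikely to have an eigenvalue in a given short
interval. One proves it by averaging over continuously distributed coupling
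constants. The operator (\ref{H}) has none. Adding a point is a discrete
operation, while moving a point raises some eigenvalues and lowers others.

For \textit{bounded} $u$ localization is nevertheless known. It was proven by
Stolz \cite{St} for $d=1$, and by Germinet, Hislop and Klein \cite{GHK} for all
$d$ at low energies. The paper \cite{GHK} follows Bourgain and Kenig \cite{BK}:
it builds a weak substitute for the Wegner estimate, scale by scale, out of
quantitative unique continuation. That tool is not available for hard spheres,
which can leave arbitrarily narrow passages or close them altogether. To our
knowledge, localization for hard spheres has remained open for every $d\geq2$.
So has the regularity of the integrated density of states $N$, even for bounded
$u$. The method of \cite{BK} gives only a logarithmic modulus of continuity,
and only in the region of localization, see \cite{GK}. The deterministic bound
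of \cite{BKl} is logarithmic as well, and requires a bounded potential and
$d\leq3$.

In this paper we settle both questions for \textit{repulsive} scatterers, that
is, for those $u$ which do not increase along the rays from the origin. We show
that for every Borel set $I\subset[0,E_0]$
\begin{equation}
\int_I E\,dN(E)\leq C\,\omega(|I|),\qquad
\omega(a)=a\log^d\left(e^d+\frac1a\right),\quad\omega(0)=0,\label{dos}
\end{equation}
where $|I|$ is the Lebesgue measure. We prove (\ref{dos}) in a finite volume
form, and deduce localization from it.

The method comes from queuing theory. Rybko, Shlosman and Vladimirov \cite{RSV}
showed that the exit rate of a server with Poisson input is an average of its
input rate. They transport all the arrivals simultaneously along a vector
field. Every exit moment then moves with a known velocity, while the mean
number of exits crossing a given point is fixed by the flux of the arrivals.
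Velocity and flux together control the density of the exits. We do the same,
with the scatterers in place of the arrivals and the eigenvalues in place of
the exits. Our vector field generates the dilations. Unlike the flow of
\cite{RSV}, it thins out the Poisson process and moves the walls of the box,
and both effects have to be paid for.

Scaling has been used in this subject before. The closest work we know is that
of Sznitman \cite{Sz2}, who applies homotheties to the Poisson cloud to get
deconcentration estimates for the principal eigenvalue. Repulsivity conditions
appear in the work of Combes, Hislop and Mourre, see \cite{CH,CHM}; in the
breather model of \cite{CHM} each scatterer has a random dilation parameter of
its own. We also use the spectral shift bound of \cite{HKNSV} and the
multiscale scheme of \cite{FS,DK}. We include their proofs, since our
potentials may be infinite and our Wegner estimate involves an average over the
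size of the box.

\section{The main result}

\subsection{Notation}

Let $d\geq1$, and let $X$ be a Poisson process on $\R^d$ of intensity $\nu>0$.
The function $u:\R^d\to[0,\infty]$ is Borel, is not zero almost everywhere, and
has bounded support. We choose the unit of length so that $u(x)=0$ for
$|x|\geq1$. Our main assumption is \textit{repulsivity}:
\begin{equation}
u(sx)\leq u(x)\quad\text{for all }x\in\R^d,\ s\geq1.\label{rep}
\end{equation}
It holds for every radial non-increasing $u$, and for every hard obstacle which
is star-shaped about the origin. We put $v=\min(u,1)$ and
$V=V_X=\sum_{z\in X}u(\cdot-z)$.

We write $\Lambda_L(x)=x+(-L,L)^d$ and $\Lambda_L=\Lambda_L(0)$. Similarly,
$B_r(x)$ and $B_r$ are Euclidean balls. The letters $c,C$ stand for positive
constants, which may depend on $d,u,\nu$ and on an upper bound $E_0$ for the
energies.

For an open set $D\subset\R^d$ consider the closed quadratic form
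\[
h[\psi]=\int|\nabla\psi|^2+V|\psi|^2,\qquad
\psi\in Q(D)=\left\{\psi\in H_0^1(D):\int V|\psi|^2<\infty\right\}.
\]
It defines a self-adjoint operator $H_D$ in the $L^2$-closure of $Q(D)$.
Functions of $H_D$ are extended by zero to the orthogonal complement. We put
$H=H_{\R^d}$. For hard spheres, $u=\infty\cdot1_{B_1}$, this is the Dirichlet
Laplacian outside the closed unit balls centered at $X$. All our operators are
real, so in the estimates we take $\psi$ real.

We will use the Poincar\'{e} inequality in the following form. Let $K$ be a
ball or a cube of diameter $\rho\geq1$, and let $0\leq w\leq1$, with
$\int_Kw\geq\sigma>0$. Then
\begin{equation}
\int_K\psi^2\leq C(d,\sigma)\,\rho^{d+2}\int_K\left(|\nabla\psi|^2+w\psi^2\right),
\qquad\psi\in H^1(K).\label{poin}
\end{equation}
Indeed, the mean value $\bar\psi$ satisfies
$\int_K(\psi-\bar\psi)^2\leq C\rho^2\int_K|\nabla\psi|^2$ and
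$\sigma\bar\psi^2\leq2\int_Kw\psi^2+2\int_K(\psi-\bar\psi)^2$.

\subsection{The dilation flow}

The flow of the vector field $x\mapsto x$, run for the time $\tau\geq0$, is the
dilation by $s=e^\tau$. We let it act on the scatterers and on the box
together:
\[
(X,D)\mapsto(sX,sD).
\]
The function $u$ is not changed, so the scatterers move apart and keep their
size. The image $sX$ is a Poisson process of intensity $s^{-d}\nu$.

\subsection{The levels}

For bounded $D$ the spectrum of $H_D$ is discrete. We call its eigenvalues
$E_1(X,D)\leq E_2(X,D)\leq\ldots$ the \textit{levels}; they are all $+\infty$
if $Q(D)=\{0\}$. Let $\psi_j$ be the corresponding orthonormal eigenfunctions,
and let $n(X,D;E)$ be the number of levels in $[0,E]$. Comparison with the
empty cube gives
\begin{equation}
E_j(X,\Lambda_L)\geq\frac{j^{2/d}}{4L^2},\qquad
n(X,\Lambda_L;E)\leq|\Lambda_L|\,E^{d/2}.\label{weyl}
\end{equation}
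By superadditivity, the \textit{integrated density of states}
\[
N(E)=\lim_{L\to\infty}\frac{\E\,n(X,\Lambda_L;E)}{|\Lambda_L|}
\]
exists, and $N(E)\leq E^{d/2}$.

We recall some consequences of the monotone convergence theorems for forms
\cite{Si}. If $V$ is replaced by $\min(V,M)$ and $M\to\infty$, the resolvents
converge strongly to that of $H_D$, and for bounded $D$ every level converges.
Also, $(H_{\Lambda_L}+1)^{-1}\to(H+1)^{-1}$ strongly as $L\to\infty$. By the
first statement and the Feynman--Kac formula, the kernel of $e^{-H_D}$ lies
between zero and the free heat kernel. So for bounded $D$ and every Borel set
$K$
\begin{equation}
\sum_{j:E_j\leq1}\int_K\psi_j^2\leq e^2\left\Vert1_Ke^{\Delta}\right\Vert_{HS}^2
\leq C|K|.\label{trace}
\end{equation}

\subsection{The Averaging Theorem and localization}

\begin{theorem}
\label{av} Let $u$ satisfy (\ref{rep}), and let $\nu>0$ and $E_0>0$. There is a
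constant $C$ such that for all $L\geq1$ and all Borel sets $I\subset[0,E_0]$
\begin{equation}
\int_L^{2L}\E\Bigl(\sum_{j:E_j(X,\Lambda_r)\in I}E_j(X,\Lambda_r)\Bigr)\frac{dr}{r}
\leq CL^d\,\omega(|I|).\label{weg}
\end{equation}
Moreover, the relation (\ref{dos}) holds. The function $N$ is absolutely
continuous, and $N'\in L^p_{loc}(0,\infty)$ for every $p<\infty$. On compact
subsets of $(0,\infty)$ it is H\"{o}lder continuous of every order less than
one.
\end{theorem}

\begin{theorem}
\label{loc} Let $u$ satisfy (\ref{rep}), and let $\nu>0$. There are $E_*>0$ and
$m>0$ such that almost surely the spectrum of $H$ in $[0,E_*)$ is pure point,
and every eigenfunction $\psi$ with the eigenvalue in $[0,E_*)$ satisfies
\[
\Vert\psi\Vert_{L^2(\Lambda_1(x))}\leq C_\psi e^{-m|x|},\qquad x\in\Z^d.
\]
Moreover, for every $p$ and all $x,y\in\Z^d$
\begin{equation}
\E\sup_{t\in\R}\left\Vert1_{\Lambda_1(x)}\,e^{-itH}1_{[0,E_*)}(H)\,
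1_{\Lambda_1(y)}\right\Vert\leq C_p(1+|x-y|)^{-p}.\label{dyn}
\end{equation}
\end{theorem}

For bounded $u$ localization is known from \cite{GHK}, without the assumption
(\ref{rep}). The main new case of Theorem \ref{loc} is that of hard spheres,
with $d\geq2$ and $\nu$ so small that the vacant set has an unbounded
component. By the FKG inequality and ergodicity, the unbounded part of the
vacant set then contains arbitrarily large balls. Its own spectrum is therefore
the whole of $[0,\infty)$, and the theorem applies to it.

\section{Proof of the Averaging Theorem}

\subsection{The velocity of the levels}

We first show that under the flow every level goes down, with a speed at least
proportional to its height. The statement is deterministic.

\begin{lemma}
\label{vel} For every $E_0$ there is $\kappa\in(0,1]$ such that for every
locally finite $X$, every bounded open $D$, and all $s\in[1,2]$,
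$E\in[0,E_0]$,
\[
n(sX,sD;s^{-\kappa}E)\geq n(X,D;E).
\]
\end{lemma}

For hard spheres this is evident, even with $s^{-2}$ in place of $s^{-\kappa}$:
the vacant set of $sX$ contains the dilated vacant set of $X$. For soft
scatterers the kinetic energy of an eigenfunction can be small, and then the
gain has to come from the potential.

\medskip

\begin{proof}
After a change of variables, the levels of $(sX,sD)$ become the eigenvalues of
the form
\[
h_s[\psi]=\int s^{-2}|\nabla\psi|^2+V_s\psi^2,\qquad
V_s(y)=\sum_{z\in X}u(s(y-z)),
\]
in the original set $D$. By (\ref{rep}), $V_s\leq V$. Put $\tau=\log s$ and
\[
U=\{y:\dist(y,X)<2\},\qquad b[\psi]=\int|\nabla\psi|^2+\int_U\psi^2 .
\]
We claim that for some $c_1=c_1(d,u)>0$
\begin{equation}
h_s[\psi]\leq h[\psi]-c_1\tau\,b[\psi],\qquad\psi\in Q(D).\label{gain}
\end{equation}

Extend $\psi$ by zero, and let $g_z(s)=\int v(s(y-z))\psi(y)^2dy$. Both $v$ and
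$u-v=(u-1)^+$ satisfy (\ref{rep}). Therefore
\begin{equation}
\int V\psi^2-\int V_s\psi^2\geq\sum_{z\in X}\bigl(g_z(1)-g_z(s)\bigr),\label{sum}
\end{equation}
and all the terms of the sum are non-negative. To estimate one of them take
$z=0$, and write $g_0(s)=\int v(y)s^{-d}\psi(y/s)^2dy$. Since $v$ is bounded
and $\psi^2\in W^{1,1}$, we may differentiate:
\begin{align*}
-sg_0'(s)&=\int v(sy)\left(d\,\psi^2+2\psi\,y\cdot\nabla\psi\right)dy\\
&\geq\frac12\int v(2y)\psi^2dy-2\int_{B_1}|\nabla\psi|^2
\geq c\int_{B_3}\psi^2-3\int_{B_3}|\nabla\psi|^2 .
\end{align*}
Here we used $2|\psi||\nabla\psi|\leq\frac12\psi^2+2|\nabla\psi|^2$, and then
(\ref{poin}) with $w=v(2\,\cdot)$. Integrating, we get
\[
g_z(1)-g_z(s)\geq\tau\Bigl(c\int_{B_3(z)}\psi^2-3\int_{B_3(z)}|\nabla\psi|^2\Bigr).
\]
Let $Y$ be a maximal subset of $X$ with all the distances at least $1$. The
balls $B_3(z)$, $z\in Y$, cover $U$, and no point lies in more than $7^d$ of
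them. In (\ref{sum}) we keep only the terms with $z\in Y$, and multiply them by
$(6\cdot7^d)^{-1}$. This gives
\[
\int V\psi^2-\int V_s\psi^2\geq\tau\Bigl(c'\int_U\psi^2-\frac12\int|\nabla\psi|^2\Bigr).
\]
As $1-s^{-2}\geq\tau$ for $s\in[1,2]$, the relation (\ref{gain}) follows.

The form $b$ need not dominate $h$, so we correct the trial functions. Let
$\chi(y)=\min\{1,(2-\dist(y,X))^+\}$. This function is $1$-Lipschitz, vanishes
outside $U$, and equals $1$ wherever $V_s\neq0$. For $0\leq t\leq\frac12$ put
$\phi=(1-t\chi)\psi$. Then
\[
|\nabla\phi|^2\leq(1+t)|\nabla\psi|^2+2t\,1_U\psi^2,\qquad
\int V_s\phi^2=(1-t)^2\int V_s\psi^2 .
\]
Hence $h_s[\phi]\leq(1-t)h_s[\psi]+2t\,b[\psi]$. Also
$\Vert\phi\Vert^2\geq\Vert\psi\Vert^2-2t\,b[\psi]$. Together with (\ref{gain})
these yield
\[
h_s[\phi]-(1-t)E\Vert\phi\Vert^2\leq(1-t)\left(h[\psi]-E\Vert\psi\Vert^2\right)
+\left(2t(1+E_0)-\tfrac12c_1\tau\right)b[\psi].
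\]
Take $\kappa=\min\{1,c_1/(4+4E_0)\}$ and $t=1-s^{-\kappa}$. Then
$t\leq\min\{\frac12,\kappa\tau\}$, and the last term is non-positive. The map
$\psi\mapsto\phi$ is linear and injective. It sends the span of the
eigenfunctions with $E_j\leq E$ to a space on which
$h_s[\phi]\leq s^{-\kappa}E\Vert\phi\Vert^2$. The min-max principle finishes
the proof.
\end{proof}

\subsection{Counting of crossings}

The flow lowers the intensity of $X$, and to restore it we have to add points.
The next lemma says that one new point pushes only a few levels back. It is
essentially the bound of \cite{HKNSV}, and is proven in the next subsection.

\begin{lemma}
\label{shift} For every $E_0$ there is $C$ such that for every locally finite
$X$, every point $z$, every cube $D$ and every Borel set $I\subset[0,E_0]$
\[
\int_I\bigl(n(X,D;E)-n(X\cup\{z\},D;E)\bigr)\,dE\leq C\omega(|I|).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{av}]
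The function $\omega$ is continuous and increasing. So, by outer regularity and
after enlarging $E_0$, it suffices to consider open sets $I\subset(0,E_0)$.

Let $\bar n(\nu,r;E)$ be the expectation of $n(X,\Lambda_r;E)$ at the intensity
$\nu$. Let $s=e^\tau\in(1,2]$, and take $\kappa$ from Lemma \ref{vel}, applied
with $2E_0$. For $E\in I$ that lemma gives
$\bar n(\nu,r;s^\kappa E)\leq\bar n(s^{-d}\nu,sr;E)$. We rewrite this as
\begin{align}
\bar n(\nu,r;s^\kappa E)-\bar n(\nu,r;E)\leq{}&
\left[\bar n(s^{-d}\nu,sr;E)-\bar n(\nu,sr;E)\right]\nonumber\\
&+\left[\bar n(\nu,sr;E)-\bar n(\nu,r;E)\right].\label{flux}
\end{align}
The left-hand side counts levels which are bound to cross $E$ within the time
$\tau$. The right-hand side is the mean number of all the crossings, split into
the contribution of the intensity and that of the walls. We integrate
(\ref{flux}) against $dE\,dr/r$ over $I\times[L,2L]$.

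Consider the first bracket. The process of intensity $\nu$ is the union of a
process of intensity $s^{-d}\nu$ and an independent one, of intensity
$(1-s^{-d})\nu\leq d\tau\nu$. Only the points in $\Lambda_{4L+1}$ matter. We
add the points of the second process one at a time, applying Lemma \ref{shift}
to each. So the first bracket contributes at most $C\tau L^d\omega(|I|)$.

The second bracket telescopes, because the measure $dr/r$ is invariant under
the flow. By (\ref{weyl}),
\[
\int_L^{2L}\left[\bar n(\nu,sr;E)-\bar n(\nu,r;E)\right]\frac{dr}{r}
\leq\int_{2L}^{2sL}\bar n(\nu,r;E)\frac{dr}{r}\leq C\tau L^d .
\]
Its contribution is thus at most $C\tau L^d|I|\leq C\tau L^d\omega(|I|)$.

For the left-hand side note that for every configuration
\[
\int_I\bigl(n(X,\Lambda_r;s^\kappa E)-n(X,\Lambda_r;E)\bigr)dE
=\sum_j\left|I\cap[s^{-\kappa}E_j,E_j)\right| .
\]
Since $I$ is open, a term with $E_j\in I$, divided by $\tau$, tends to
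$\kappa E_j$ as $\tau\to0$. We divide the integrated inequality by $\tau$ and
apply Fatou's lemma. The result is (\ref{weg}).

The measures $d\bar n(\nu,r;\cdot)/|\Lambda_r|$ converge vaguely to $dN$. So
(\ref{weg}), divided by $L^d$, gives in the limit (\ref{dos}) for open sets,
and hence for Borel sets. There is no atom at zero, as $N(E)\leq E^{d/2}$.
Therefore $N$ is absolutely continuous. The H\"{o}lder continuity is
(\ref{dos}) for intervals. Finally, (\ref{dos}) applied to
$I=\{E\leq E_0:EN'(E)>t\}$ shows that $|I|\leq C\exp(-ct^{1/d})$. This gives
the statement about $L^p$.
\end{proof}

\subsection{The effect of one scatterer}

\begin{proof}[Proof of Lemma \ref{shift}]
Replace the two potentials by $W=\min(V_X,M)$ and
$W'=\min(V_{X\cup\{z\}},M)$. By Fatou's lemma it is enough to get a bound which
is uniform in $M$. Note that $0\leq W\leq W'$, and $W=W'$ outside $B_1(z)$. Let
$A=e^{\Delta-W}$ and $A'=e^{\Delta-W'}$, with Dirichlet conditions on
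$\partial D$, and let $T=A-A'$. If $\beta$ is the Brownian motion generated by
$\Delta$, then
\[
Tf(x)=\mathbf{E}_x\left[\Bigl(e^{-\int_0^1W(\beta_t)dt}-e^{-\int_0^1W'(\beta_t)dt}\Bigr)
f(\beta_1);\ \beta[0,1]\subset D\right].
\]
For $r\geq2$ define $T_r$ in the same way, with $D\cap\Lambda_r(z)$ in place of
$D$. The kernel of $T-T_r$ is symmetric and non-negative. It involves only the
paths which visit both $B_1(z)$ and the complement of $\Lambda_r(z)$. By the
Schur test, $\Vert T-T_r\Vert\leq Ce^{-cr^2}$.

The operator $T_r$ is a difference of two positive operators. By comparison
with the empty cube $\Lambda_r(z)$, the $k$-th eigenvalue of each is at most
$\exp(-k^{2/d}/(4r^2))$. So the singular value of $T$ with the index $2k-1$ is
at most $2\exp(-k^{2/d}/(4r^2))+Ce^{-cr^2}$. We choose $r=2k^{1/(2d)}$ and
obtain
\[
T=\sum_{k\geq1}t_k\Pi_k,\qquad|t_k|\leq C\exp(-ck^{1/d}),
\]
where the $\Pi_k$ are orthogonal projections of rank one.

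Let $A_k=A'+\sum_{i\leq k}t_i\Pi_i$. For $\lambda>0$ let $q_k(\lambda)$ be the
number of eigenvalues of $A_k$ in $[\lambda,\infty)$. By interlacing, the
difference $q_k-q_{k-1}$ has a constant sign, and its modulus is at most $1$.
Its integral over $(0,\infty)$ is the difference of the traces of the positive
parts of $A_k$ and $A_{k-1}$, so its modulus is at most $|t_k|$. Since
$A_k\to A$ in norm, for almost every $E$ the integrand of the lemma equals
$\sum_k(q_k-q_{k-1})(e^{-E})$. After the substitution $\lambda=e^{-E}$ we see
that its integral over $I$ is at most
\[
e^{E_0}\sum_k\min\{|I|,|t_k|\}\leq C\omega(|I|).
\]
For the last step split the sum at $k=C\log^d(e^d+1/|I|)$.
\end{proof}

\section{Proof of localization}

We follow the scheme of \cite{DK}. The estimate (\ref{weg}) does not control a
cube of a prescribed size. For that reason we define good sites through
solutions of the equation, with no boundary conditions. It will then be enough
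that \textit{some} cube around a site has no level near $E$. In this section
$|\cdot|$ is the maximum norm, and a \textit{site} is a point of $\Z^d$.

\subsection{Solutions and good sites}

Let $\Lambda$ be a cube and $E\in[0,1]$. We call $\psi\in H^1(\Lambda)$ an
\textit{$E$-solution} in $\Lambda$ if $\int_\Lambda V\psi^2<\infty$ and
\[
\int\nabla\psi\cdot\nabla g+V\psi g=E\int\psi g\quad\text{for all }g\in Q(\Lambda).
\]
Restrictions of solutions to smaller cubes are solutions. So are the
restrictions of the eigenfunctions of $H_D$, $D\supset\Lambda$. If $\theta$ is
Lipschitz and vanishes on $\partial\Lambda$, then the choice $g=\theta^2\psi$
gives
\begin{equation}
h[\theta\psi]=E\Vert\theta\psi\Vert^2+\int|\nabla\theta|^2\psi^2 .\label{ims}
\end{equation}
For a site $y$ we write $a(y)=\Vert\psi\Vert_{L^2(\Lambda_1(y))}$. It follows
from (\ref{ims}) that
\begin{equation}
\Vert\nabla\psi\Vert_{L^2(\Lambda_{1/2}(y))}\leq Ca(y)\quad
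\text{if }\Lambda_1(y)\subset\Lambda.\label{cac}
\end{equation}

\begin{lemma}
\label{cut} Let $\psi$ be an $E$-solution in $\Lambda_{L+1}(x)$. Suppose that
$\dist(E,\spec H_D)>\varepsilon$ for some cube $D\supset\Lambda_{L+1}(x)$. Let
$S$ be a non-empty set of sites within the distance $L-1$ from $x$, and let
$\partial S$ be the set of sites at the distance exactly $1$ from $S$. Then
\[
\max_Sa\leq C\varepsilon^{-1}L^{d/2}\max_{\partial S}a .
\]
\end{lemma}

\begin{proof}
Fix $\theta_0\in C_c^\infty(\Lambda_{3/2})$, with $0\leq\theta_0\leq1$ and
$\theta_0=1$ on $\Lambda_1$. Put $\theta=1-\prod_{y\in S}(1-\theta_0(\cdot-y))$.
Its first and second derivatives are bounded by $C$. They vanish outside the
closures of the cubes $\Lambda_{1/2}(y)$, $y\in\partial S$. For $g\in Q(D)$ we
test the equation with $\theta g$ and integrate by parts:
\[
h(\theta\psi,g)-E\int\theta\psi g=-\int(2\nabla\theta\cdot\nabla\psi+\psi\Delta\theta)\,g .
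\]
So $\theta\psi$ belongs to the domain of $H_D$. By (\ref{cac}),
\[
\varepsilon\Vert\theta\psi\Vert\leq\Vert(H_D-E)\theta\psi\Vert
\leq CL^{d/2}\max_{\partial S}a .
\]
It remains to note that $a(y)\leq\Vert\theta\psi\Vert$ for $y\in S$.
\end{proof}

Let $L_0$ be an integer, which will be taken large, depending only on
$d,u,\nu$. Put
\[
\gamma=L_0^{-1/6},\qquad E_*=\gamma^2,\qquad L_{k+1}=\lfloor L_k^{3/2}\rfloor,
\]
\[
m_0=\frac\gamma2,\qquad m_{k+1}=m_k\left(1-500\frac{L_k}{L_{k+1}}\right).
\]
For $L_0$ large all the $m_k$ are at least $\gamma/4$, and hence
$m_kL_k\geq L_k^{5/6}/4$.

We call a site $x$ \textit{$(k,E)$-good} if every $E$-solution in
$\Lambda_{L_k+1}(x)$ satisfies
\begin{equation}
a(x)\leq e^{-m_kL_k}\max_{|y-x|\leq L_k}a(y),\label{good}
\end{equation}
and \textit{$(k,E)$-bad} otherwise. This property depends only on
$X\cap\Lambda_{L_k+2}(x)$. Define
\[
P_k=\sup_{|x-y|>9L_k}\Pr\left\{\text{for some }E\in[0,E_*]\text{ both }x
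\text{ and }y\text{ are }(k,E)\text{-bad}\right\}.
\]

{\small In the definition of a solution it is enough to take
$g=(H_\Lambda+1)^{-1}f$, with $f$ from a countable dense subset of $L^2$. So
the events above are projections of Borel sets of configurations, energies and
functions. They are measurable for the completed Poisson measure.}

\begin{lemma}
\label{msa} If $L_0$ is large enough, then $P_k\leq L_k^{-20d-k}$ for all
$k\geq0$.
\end{lemma}

The proof occupies the next two subsections.

\subsection{The first scale}

Let $L=L_0$, $\Lambda=\Lambda_{L+1}(x)$ and $\rho=L^{1/(4d+8)}$. Partition
$\R^d$ into cubes of side $\rho$. Suppose that every one of them which meets
$\Lambda$ contains a point of $X$ at the distance more than $1$ from its
boundary. This fails with the probability at most
$CL^de^{-\nu(\rho-2)^d}\leq L^{-20d}$. Applying (\ref{poin}) in each of these
cubes, with $w$ a translate of $v$, we get
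\[
h[\phi]\geq cL^{-1/4}\Vert\phi\Vert^2\geq4\gamma^2\Vert\phi\Vert^2,\qquad\phi\in Q(\Lambda).
\]

Let $\psi$ be an $E$-solution in $\Lambda$, with $E\leq\gamma^2$. In
(\ref{ims}) take $\theta(y)=e^{-\gamma|y-x|}-e^{-\gamma(L+1)}$. Since
$|\nabla\theta|^2\leq2\gamma^2\theta^2+2\gamma^2e^{-2\gamma L}$, we obtain
\[
\Vert\theta\psi\Vert^2\leq2e^{-2\gamma L}\Vert\psi\Vert^2_{L^2(\Lambda)} .
\]
On $\Lambda_1(x)$ we have $\theta\geq\frac12$. Hence
$a(x)\leq CL^{d/2}e^{-\gamma L}\max_{|y-x|\leq L}a(y)$. As $\gamma L=L^{5/6}$,
for $L_0$ large the site $x$ is $(0,E)$-good for all $E\in[0,E_*]$. Thus
$P_0\leq L_0^{-20d}$.

\subsection{The induction step}

Put $\ell=L_k$, $L=L_{k+1}$ and $\varepsilon=\exp(-L^{1/3})$. We call a site
$x$ \textit{$E$-resonant} if
\[
\dist\left(E,\spec H_{\Lambda_r(x)}\right)\leq\varepsilon\quad
\text{for \textit{all} }r\in[2L,4L].
\]
We call it \textit{$E$-crowded} if within the distance $L$ from $x$ there are
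four $(k,E)$-bad sites, at pairwise distances greater than $9\ell$.

\begin{lemma}
\label{step} Let $E\in[0,E_*]$. If $x$ is neither $E$-resonant nor $E$-crowded,
then it is $(k+1,E)$-good.
\end{lemma}

\begin{proof}
Let $\psi$ be an $E$-solution in $\Lambda_{L+1}(x)$, and let $\mathcal{B}$ be
the set of $(k,E)$-bad sites within the distance $L$ from $x$. There are at
most three sites $y_i$ such that every site of $\mathcal{B}$ is within $9\ell$
from one of them. Join two sites of $\mathcal{B}$ if the distance between them
is $1$. Then every connected component of $\mathcal{B}$ has diameter less than
$3(18\ell+1)\leq57\ell$.

Let $y\in\mathcal{B}$, $|y-x|\leq L-60\ell$, and let $S$ be its component. All
the sites of $\partial S$ are $(k,E)$-good. We apply Lemma \ref{cut}, and then
(\ref{good}) at these sites. The resulting factor is
\[
C\varepsilon^{-1}L^{d/2}e^{-m_k\ell}\leq
C\ell^{d}\exp\left(\ell^{1/2}-\ell^{5/6}/4\right)\leq\tfrac12 ,
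\]
and so
\begin{equation}
a(y)\leq\frac12\max_{|y'-y|\leq60\ell}a(y').\label{half}
\end{equation}

Consider the non-decreasing function $F(r)=\max_{|y-x|\leq r}a(y)$. Call a
multiple $r$ of $\ell$ \textit{free} if $0\leq r\leq L-60\ell$ and $r$ differs
from each $|y_i-x|$ by more than $70\ell$. There are at least
$L/\ell-60-3\cdot141\geq L/\ell-500$ free values. Let $r$ be free, and let
$F(r)$ be attained at $y$. If $y\in\mathcal{B}$, then $|y-x|\leq r-60\ell$, and
(\ref{half}) forces $F(r)=0$. Otherwise (\ref{good}) applies at $y$. In both
cases $F(r)\leq e^{-m_k\ell}F(r+\ell)$. Therefore
\[
a(x)=F(0)\leq e^{-m_k(L-500\ell)}F(L)=e^{-m_{k+1}L}F(L),
\]
as claimed.
\end{proof}

Now let $|x-y|>9L$, and suppose that both sites are $(k+1,E)$-bad for some
$E\in[0,E_*]$. By Lemma \ref{step}, either one of them is $E$-crowded, or both
are $E$-resonant.

In the first case we split the four bad sites into two pairs. The events that a
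given pair is bad at some common energy depend on disjoint regions, so they are
independent. Hence the first case has the probability at most
$2(2L+1)^{4d}P_k^2$.

In the second case let $I$ be the set of non-negative numbers within
$2\varepsilon$ from $[0,2]\cap\spec H_{\Lambda_{2L}(x)}$. Then
$I\subset[0,4]$, and $|I|\leq CL^d\varepsilon$ by (\ref{weyl}). For every
$r\in[2L,4L]$ the cube $\Lambda_r(y)$ has a level in $I$, and that level is at
least $(8L)^{-2}$. So
\[
\int_{2L}^{4L}\sum_{j:E_j(X,\Lambda_r(y))\in I}E_j(X,\Lambda_r(y))\,\frac{dr}{r}
\geq\frac{\log2}{64L^2}.
\]
The set $I$ is independent of $X\cap\Lambda_{4L+1}(y)$. We condition on $I$,
and apply Theorem \ref{av} with $E_0=4$ and the Markov inequality. The second
case thus has the probability at most
$CL^{d+2}\omega(CL^d\varepsilon)\leq\exp(-L^{1/3}/2)$.

Suppose that $P_k\leq\ell^{-p}$, where $p=20d+k$. Since $\ell\geq L^{2/3}$, we
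have shown that
\[
P_{k+1}\leq CL^{4d-4p/3}+\exp(-L^{1/3}/2).
\]
Here $4p/3-4d\geq p+2$ and $k\leq\log L$. So for $L_0$ large, uniformly in $k$,
the right-hand side is at most $L^{-p-1}$. This proves Lemma \ref{msa}.

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{loc}]
We start with (\ref{dyn}), which we derive in the manner of \cite{GK0}. Let
$9L_k<|x-y|\leq9L_{k+1}$. Outside an event of probability at most $P_k$, for
every $E\in[0,E_*]$ one of the sites $x,y$ is $(k,E)$-good. Let $D$ be a cube
containing $K=\Lambda_{L_k+1}(x)\cup\Lambda_{L_k+1}(y)$. Let $f$ be continuous,
with $|f|\leq1$ and $f=0$ on $[E_*,\infty)$. Expanding in the eigenfunctions of
$H_D$ and using (\ref{good}) and (\ref{trace}), we get
\[
\left\Vert1_{\Lambda_1(x)}f(H_D)1_{\Lambda_1(y)}\right\Vert
\leq e^{-m_kL_k}\sum_{j:E_j\leq E_*}\int_K\psi_j^2\leq CL_k^de^{-\gamma L_k/4}.
\]
This bound survives strong limits. So it holds for $H$ in place of $H_D$, and
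then also for $f(E)=e^{-itE}1_{[0,E_*)}(E)$, for all $t$ at once. The left-hand
side of (\ref{dyn}) is therefore at most
$L_k^{-20d-k}+CL_k^de^{-\gamma L_k/4}$. As $L_k\geq(|x-y|/9)^{2/3}$, this
decays faster than any power of $|x-y|$.

By (\ref{dyn}), almost surely the suprema in it are summable over $x$, for
every $y$. Let $\phi\in L^2$ have bounded support, and let
$\phi_*=1_{[0,E_*)}(H)\phi$. The functions $e^{-itH}\phi_*$, $t\in\R$, are then
bounded in $H^1$ and have uniformly small tails. So they form a precompact
subset of $L^2$. A vector with a precompact orbit under a unitary group belongs
to the pure point subspace. The vectors $\phi_*$ are dense in the range of
$1_{[0,E_*)}(H)$, and so the spectrum in $[0,E_*)$ is pure point.

It remains to prove the decay. By Lemma \ref{msa} and the Borel--Cantelli
lemma, almost surely the following holds for every site $x$ and all large $k$:
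if $E\in[0,E_*]$ and $x$ is $(k,E)$-bad, then all the sites $y$ with
$9L_k<|y-x|\leq30L_{k+1}$ are $(k,E)$-good. Let $H\psi=E\psi$, with $E<E_*$ and
$\Vert\psi\Vert=1$, and choose $x$ with $a(x)>0$. Since $a\leq1$, the
inequality (\ref{good}) fails at $x$ for all large $k$. Take a distant site
$y$, put $R=|y-x|$, and choose $k$ so that $20L_k<R\leq20L_{k+1}$. All the
sites within $R/2$ from $y$ are $(k,E)$-good. Starting from $y$, we can apply
(\ref{good}) at least $R/(2L_k)$ times. Hence $a(y)\leq e^{-\gamma R/8}$.
\end{proof}

\section{Where the regularity fails}

The average over $r$ cannot be removed from (\ref{weg}). With positive
probability no scatterer touches a given cube, and then its levels are those of
the free Laplacian. So for a fixed cube the mean distribution of the levels has
atoms.

The sign of the potential matters as well. The following example is the Poisson
version of an argument of Halperin, see \cite{ST}. Let $d=1$ and
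$u=-1_{(-1,1)}$. A single well has an eigenvalue $-k^2<0$, and its
eigenfunction decays as $e^{-k|x|}$. For $r\geq2$, the points of $X$ with no
neighbor within the distance $2r$ have the density $\nu e^{-4\nu r}$. Around
each such point $z$ we cut the eigenfunction off smoothly, to the interval
$(z-r,z+r)$. The resulting functions $\phi$ have disjoint supports, and satisfy
$\Vert(H+k^2)\phi\Vert\leq\varepsilon\Vert\phi\Vert$ with
$\varepsilon=Ce^{-kr}$. The same inequality holds on their span. So the measure
$dN$ gives to the segment $[-k^2-\varepsilon,-k^2+\varepsilon]$ the mass at
least
\[
\nu e^{-4\nu r}=c\,\varepsilon^{4\nu/k}.
\]
Thus $N$ is not H\"{o}lder continuous of any order greater than $4\nu/k$, and
for small $\nu$ the conclusion of Theorem \ref{av} fails at this non-zero
energy.

Two questions remain open. Our proof says nothing about non-negative $u$ which
violate (\ref{rep}), since for them the flow may move some levels upwards. It
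also stops short of Lipschitz continuity, by the logarithmic factor in $\omega$,
which enters only through Lemma \ref{shift}. We conjecture that for repulsive
scatterers this factor can be dropped, so that the density of states is locally
bounded.

\end{document}
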